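\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{On typical boundary points of hyperbolic components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the rational map at a typical point, for harmonic measure, of the boundary of a hyperbolic component. No assumption is made on the degree or on the connectivity of the Julia and Fatou sets. We show that exactly one degeneration occurs. Either a single critical point reaches the Julia set and the map is Collet--Eckmann, or a single attracting cycle becomes a Siegel cycle with Diophantine rotation number.

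The expansion statement holds for a marked point in any holomorphic family. It contains the theorem of Graczyk--\'Swi\c{a}tek and Smirnov that almost every point on the boundary of the Mandelbrot set is Collet--Eckmann.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\Rat_d$ denote the space of rational maps of degree $d\geq 2$. A map in $\Rat_d$ is \emph{hyperbolic} when every critical orbit tends to an attracting cycle. Such maps form an open set, whose components are the \emph{hyperbolic components}.

The dynamics inside a hyperbolic component $\mathcal H$ can be read from a model. For connected Julia sets the model is a post-critically finite map \cite{McM88, Mil12}. For disconnected Julia sets with finitely connected Fatou components, Luo \cite{Luo20} found a substitute, a tree mapping scheme, which lies at infinity in the moduli space. These models do not say what the maps on $\partial\mathcal H$ look like. Detailed descriptions of $\partial \mathcal H$ have mostly been confined to families in which external rays or puzzles are available.

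In this paper we determine how the dynamics degenerates at a typical point of $\partial\mathcal H$, for every $\mathcal H$. The method is to run a Brownian motion in the parameter space until it leaves $\mathcal H$. The iterates of a critical point are then time-changed Brownian motions on the sphere, and this replaces the combinatorics.

\subsection*{Harmonic measure and degenerations}
Let $\Lambda\subseteq\C^m$ be open and let $\Omega\subseteq\Lambda$ be an open subset. \emph{Harmonic measure} on $\partial\Omega\cap\Lambda$ is the law of the point at which Euclidean Brownian motion first leaves $\Omega$. The words \emph{almost every} always refer to this measure, for an arbitrary starting point. On $\Rat_d$ we use any holomorphic coordinates; the results hold for every choice.

Follow the attracting cycles and the critical points along a path in $\mathcal H$ ending at $f\in\partial\mathcal H$. Two kinds of \emph{degeneration} can occur at $f$:
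\begin{itemize}
\item an attracting cycle becomes indifferent;
\item a critical point ceases to be attracted by a cycle that remains attracting.
\end{itemize}
At least one occurs, since $f$ is not hyperbolic, and several may occur together. Our main result is the following, where $\|\cdot\|$ is the spherical norm.

\begin{theorem}\label{thm:main}
Let $\mathcal H\subseteq\Rat_d$ be any hyperbolic component. At almost every $f\in\partial\mathcal H$ exactly one degeneration occurs, and one of the following holds.
\begin{enumerate}
\item Exactly one critical point $c$ lies in the Julia set. It satisfies the Collet--Eckmann condition
$$
\liminf_{n\to\infty}\frac1n\log\|Df^n(f(c))\|>0,
$$
and the other $2d-3$ critical points are attracted to attracting cycles.
\item Exactly one of the attracting cycles of $\mathcal H$ has become indifferent, and it is a Siegel cycle with Diophantine rotation number. The other cycles remain attracting and attract the same critical points as in $\mathcal H$.
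\end{enumerate}
\end{theorem}

\begin{remark}
Harmonic measure charges every nonempty open piece of $\partial\mathcal H$. Indeed, if such a piece were polar, the Lyapunov exponent would be harmonic across it. This is impossible on the bifurcation locus \cite{DeM03}.

In case (2), we make no claim about the critical points that were attracted to the degenerating cycle.
\end{remark}

The expansion in case (1) comes from a more general statement, which involves neither hyperbolicity nor critical points.

\begin{theorem}\label{thm:ce}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of rational maps of degree at least $2$, with an attracting cycle that depends holomorphically on $\lambda\in\Lambda$. Let $a:\Lambda\to\hat\C$ be holomorphic, and let $\Omega$ be the set of parameters for which $a(\lambda)$ is attracted to the cycle. For almost every $\lambda\in\partial\Omega\cap\Lambda$, the orbit $x_n=f_\lambda^n(a(\lambda))$ satisfies, for some $n_0$,
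$$
\liminf_{n\to\infty}\frac1n\log\|Df_\lambda^n(x_{n_0})\|>0
\quad\text{and}\quad
\lim_{n\to\infty}\frac1n\log\|Df_\lambda(x_n)\|=0 .
$$
\end{theorem}

\subsection*{Discussion on related work}
For the family $z^d+\lambda$, Graczyk and \'Swi\c{a}tek \cite{GS00} and Smirnov \cite{Smi00} proved that almost every point on the boundary of the connectedness locus is Collet--Eckmann. Their arguments use the combinatorics of unicritical polynomials. Expansion at typical parameters for bifurcation measures was studied by De Th\'elin, Gauthier and Vigny \cite{DGV21} and by Ji and Xie \cite{JX23}. Those measures are defined by the activity of a marked point in the whole family, whereas ours is attached to one component.

Boundaries of hyperbolic components have been described for McMullen maps by Qiu, Roesch, Wang and Yin \cite{QRWY15}, and for polynomials by Cao, Wang and Yin \cite{CWY22, CWY25} and by Gao, Wang and Wang \cite{GWW25}. These works give topological information that our method does not.

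Theorem \ref{thm:main} marks a difference with Kleinian groups. Most boundary points of a Bers slice are totally degenerate \cite{Ber70}, so they lose all of their moduli at once. At a typical boundary point of $\mathcal H$, only one cycle or one critical point degenerates.

Several of our tools are borrowed. The inductive control of a critical orbit follows the strategy of Benedicks and Carleson \cite{BC85}, and we select expanding blocks as in Pliss's lemma. The transversality series in \S\ref{sec:trans} is that of Tsujii \cite{Tsu00} and Levin \cite{Lev14}. Levin proved transversality for summable critical points. We also need it between a critical point and a multiplier, and we obtain both from the Brownian form of Privalov's uniqueness theorem. The last step uses Gebelein's correlation inequality.

\subsection*{Application: geometry of the limiting Julia sets}
A map in case (1) has an attracting cycle and no parabolic cycle. The theorems of Graczyk and Smirnov \cite{GSm98} and of Przytycki and Rohde \cite{PR98} on Collet--Eckmann maps therefore give the following.

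\begin{cor}
For almost every $f\in\partial\mathcal H$ at which the cycles of $\mathcal H$ remain attracting, the Fatou components of $f$ are H\"older domains and the Julia set has Hausdorff dimension less than $2$.
\end{cor}

\subsection*{Structure of the paper}
In \S\ref{sec:depth} we define the depth of an attracted point and collect estimates for Brownian paths. Examples are given in \S\ref{sec:eg}. We prove Theorem \ref{thm:ce} in \S\ref{sec:exp}, transversality in \S\ref{sec:trans}, and Theorem \ref{thm:main} in \S\ref{sec:single}.

\section{Depth of attracted points}\label{sec:depth}
In this section we fix the local setting and construct a superharmonic function that measures depth.

\subsection*{The local setting}
A path that exits inside a ball $W$ stays in $W$ from some rational time on. By the Markov property and a countable cover, we may therefore work in a ball $W$, as small as we like, centered at a parameter $\lambda_0$.

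Let $p(\lambda)$ be a point of the attracting cycle, let $q$ be its period, and put $F_\lambda=f_\lambda^q$. After a holomorphic conjugation, $p(\lambda)=\infty$. We write
$$
a_n(\lambda)=F_\lambda^n(a(\lambda)),\qquad \Omega=\{\lambda\in W: a_n(\lambda)\to\infty\}.
$$
Fix a round disk $\Delta$ about $\infty$ such that every $F_\lambda$ contracts a fixed neighborhood of $\overline\Delta$ into a fixed smaller disk about $\infty$. The \emph{depth} $N_\lambda(z)$ is the least $n\geq0$ with $F_\lambda^n(z)\in\Delta$, and is $\infty$ if there is none. Put $N(\lambda)=N_\lambda(a(\lambda))$.

Derivatives $DF_\lambda^n$ are Euclidean. We use them only along orbit segments in a fixed bounded set, where $F$ and its first two derivatives in $(\lambda,z)$ are bounded. Choose $L\geq2$ bounding $|F'_\lambda|$ there, and so large that the $n$-th iterates of two pairs $(\lambda,z)$, $(\lambda',z')$ at distance $\delta$ are at spherical distance at most $L^n\delta$. Then
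\begin{equation}\label{eq:lip}
F_\lambda^n(z)\in\overline\Delta\ \text{ and }\ L^n\delta\leq\delta_0\quad\Longrightarrow\quad N_{\lambda'}(z')\leq n+1,
\end{equation}
for a fixed $\delta_0>0$. In particular, a pair at distance $\delta$ from a pair of infinite depth has depth at least $\log(1/\delta)/\log L-O(1)$.

\subsection*{A superharmonic function}
\begin{lem}\label{lem:phi}
After shrinking $W$, there are $\vartheta>1$ and a continuous plurisuperharmonic function $\Phi(\lambda,z)$ on $\{N_\lambda(z)<\infty\}$ with
$$
\Phi(\lambda,z)\asymp\vartheta^{-N_\lambda(z)}.
$$
Near $z=\infty$ it is independent of $\lambda$, and its Riesz measure charges a fixed curve in $\Delta$.
\end{lem}
\begin{proof}
Let $U$ be the immediate basin of $\infty$ for $F_0=F_{\lambda_0}$, and let $g$ be its Green function with pole at $\infty$. The map $F_0:U\to U$ is proper of degree at least $2$. So $g\circ F_0$ is a sum of at least two Green functions, one of which is $g$. By Harnack's inequality in the pole, there are $c,C>0$ with
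\begin{equation}\label{eq:green}
(1+2c)\,g\leq g\circ F_0\leq C g
\end{equation}
outside a compact subset of $U$. Iterating the first inequality shows that $g\to0$ at $\partial U$.

Put $\vartheta=1+c$. Choose $b_0\ll b_1\ll b$, with $b$ so small that \eqref{eq:green} holds where $g\leq b$. Let
$$
K=\{g\geq b_0\},\qquad K'=\{g>b\},\qquad u=b_1+\min(g,B),
$$
where $B$ is large. For $\lambda=\lambda_0$, and hence for nearby $\lambda$, the map $F_\lambda$ sends $\overline{K'}$ into $K'$, and
$$
g\circ F_\lambda>\vartheta g\text{ on }K-K',\qquad
u\circ F_\lambda<\vartheta u\text{ on }\partial K,\qquad
u\circ F_\lambda>\vartheta u\text{ on }\partial K'.
$$
Let $n_1$ and $n_2$ be the first times at which the orbit of $z$ lies in $K$ and in $K'$. Both differ from $N_\lambda(z)$ by a bounded amount. Define
$$
\Phi(\lambda,z)=\min_{n_1\leq n\leq n_2}\vartheta^{-n}u(F_\lambda^n(z)).
$$
Under a small perturbation of $(\lambda,z)$, the range of indices can change in only two ways. It may lose $n_1$, if $F_\lambda^{n_1}(z)\in\partial K$, or lose $n_2$, if $F_\lambda^{n_2-1}(z)\in\partial K'$. By the last two inequalities, the lost term is not minimal. So $\Phi$ is locally the minimum of a fixed finite family of continuous plurisuperharmonic functions. On $K'$ it equals $u$, whose Riesz measure lies on the curve $\{g=B\}$.
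\end{proof}

\subsection*{Brownian paths}
Let $\lambda_t$ be Brownian motion started in $\Omega$, let $\zeta$ be its exit time from $\Omega$, and put $\lambda_*=\lambda_\zeta$. We work on the event $\lambda_*\in W$. Let
$$
\tau_n=\inf\{t: a_n(\lambda_t)\notin\Delta\}.
$$
These times increase to $\zeta$. For large $n$ we have $\tau_n<\zeta$ and $a_n(\lambda_{\tau_n})\in\partial\Delta$.

We use three standard facts (see \cite{RY99} for background).
\begin{itemize}
\item The image of $\lambda_t$ under a meromorphic function is a time-changed spherical Brownian motion, possibly stopped.
\item Almost surely, $\lambda_t$ avoids a given countable union of proper analytic sets at all positive times.
\item Almost surely, for every $\eta>0$, every sufficiently short time interval $I\subseteq[0,\zeta]$ and every complex linear form $\xi$ of norm $1$,
\begin{equation}\label{eq:rough}
|I|^{1/2+\eta}\leq\diam\xi(\lambda_I)\leq\diam\lambda_I\leq|I|^{1/2-\eta}.
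\end{equation}
\end{itemize}
The upper bound in \eqref{eq:rough} is L\'evy's modulus of continuity. For the lower bound, the probability that $\diam\xi(\lambda_I)\leq|I|^{1/2+\eta/2}$ for given $I$ and $\xi$ is $O(\exp(-c|I|^{-\eta}))$. One applies Borel--Cantelli to dyadic intervals and a net of forms.

\begin{lem}\label{lem:tail}
There is $c_1>0$, depending only on $W$, with the following properties.
\begin{enumerate}
\item Almost surely, $\diam\lambda_{[\tau_n,\zeta]}\leq e^{-c_1n}$ for all large $n$.
\item Let $\mu\in W$. Run spherical Brownian motion from $z_0\in\overline\Delta$ until it leaves the basin of $\infty$ for $F_\mu$. Outside an event of probability $O(e^{-c_1n})$, the part of the path after it first has depth at least $n$ has diameter at most $e^{-c_1n}$. The Green function of the basin satisfies $G(z_0,z)=O(\vartheta^{-N_\mu(z)})$ when $N_\mu(z)\geq2$. These bounds are uniform in $\mu$ and $z_0$.
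\end{enumerate}
\end{lem}
\begin{proof}
The process $\Phi(\lambda_t,a(\lambda_t))$ is a positive supermartingale, and it is $O(\vartheta^{-n})$ at time $\tau_n$. So the depth falls below $n/2$ after $\tau_n$ with probability $O(\vartheta^{-n/2})$.

By the maximum principle, the Green function of $\Omega$ is $O(\Phi)$ away from its pole. The expected time spent at depth at least $n/2$ is therefore $O(\vartheta^{-n/2})$. Hence $\zeta-\tau_n\leq\vartheta^{-n/4}$ outside an event of probability $O(\vartheta^{-n/4})$. In that time the path moves less than $\vartheta^{-n/10}$, with probability $1-O(\vartheta^{-n})$. Borel--Cantelli gives (1).

For (2), let $\nu$ be the Riesz measure of $\Phi$ on the fixed curve in $\Delta$. The Riesz decomposition and Harnack's inequality give
$$
\Phi(\mu,z)\gtrsim\int G(w,z)\,d\nu(w)\gtrsim G(z_0,z)
$$
when $N_\mu(z)\geq2$, uniformly. The rest is the same as in (1).
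\end{proof}

\section{Examples}\label{sec:eg}
\subsection*{The Mandelbrot set}
Take $f_\lambda(z)=z^2+\lambda$ and $a(\lambda)=\lambda$, with the fixed point at $\infty$. Then $\Omega$ is the complement of the Mandelbrot set, and Theorem \ref{thm:ce} gives the Collet--Eckmann statement of \cite{GS00, Smi00}.

\subsection*{Cantor sets of circles}
For small $\lambda\neq0$, the Julia set of $z^2+\lambda/z^3$ is a Cantor set of circles \cite{McM88}. This family motivates the models in \cite{Luo20}. Theorem \ref{thm:ce} shows that almost every point on the boundary of the corresponding component of the $\lambda$-plane is Collet--Eckmann.

The five free critical orbits are rotations of one another, so they degenerate together. Thus Theorem \ref{thm:main} can fail in a subfamily. Its proof uses the full space $\Rat_d$ only in \S\ref{subsec:trans}.

\subsection*{Components of disjoint type}
Suppose each attracting cycle of $\mathcal H$ attracts exactly one critical point. A cycle that remains attracting must keep that critical point. So only case (2) of Theorem \ref{thm:main} occurs.

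\section{From Brownian paths to expanding orbits}\label{sec:exp}
Write $F_*=F_{\lambda_*}$ and $v_n=a_n(\lambda_*)$. In this section we prove the following.

\begin{prop}\label{prop:exp}
There is $c>0$, depending only on $W$, such that almost surely the following hold for every sufficiently small $\varepsilon>0$.
\begin{enumerate}
\item For all large $n$ and all $j\geq0$, we have $|DF_*^j(v_n)|\geq e^{cj-\varepsilon n}$.
\item There is $\gamma_\varepsilon>0$ such that, for all large $n$,
$$
|a_n(\lambda_t)-v_n|\leq e^{-\gamma_\varepsilon n}\qquad\text{when }\ \tau_{n+\lfloor\varepsilon n\rfloor+1}\leq t\leq\zeta .
$$
\end{enumerate}
\end{prop}

The idea is as follows. After time $\tau_n$ the parameter moves by an exponentially small amount, so the first $\varepsilon n$ iterates of the map are essentially fixed. Meanwhile $a_n$ performs a Brownian motion in the basin, and its orbit acquires $\varepsilon n$ typical steps. We then show that these steps survive in the limit.

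\subsection{Windows}
Fix a small $\varepsilon>0$. For each $n$ put $M=M_n=\lfloor\varepsilon n\rfloor$ and $\mu=\lambda_{\tau_n}$. Let $D_j$ be the component of $F_\mu^{-j}(\Delta)$ containing $\Delta$. Let $s_n$ be the first time after $\tau_n$ at which $a_n(\lambda_t)$ reaches $\partial D_M$. We call $[\tau_n,s_n]$ the $n$-th \emph{window}.

By Lemma \ref{lem:tail}(1), for large $n$ and $t\in[\tau_n,\zeta]$,
\begin{equation}\label{eq:frozen}
L^{2M}|\lambda_t-\mu|\leq e^{-c_1n/2}.
\end{equation}
By \eqref{eq:lip}, $a_{n+M+1}(\lambda_t)\in\Delta$ throughout the window. Hence
\begin{equation}\label{eq:sn}
s_n<\tau_{n+M+1}<\zeta .
\end{equation}
Put $y_n=a_n(\lambda_{s_n})$ and $b_i=F_\mu^i(y_n)$ for $0\leq i\leq M$. Fix the constants
$$
c_2=\frac{c_1}{3},\qquad \eta=\min\Big(\frac12,\frac{c_2}{3\log L}\Big),\qquad \gamma=\frac{c_1\eta}{2},
$$
and let $\delta=e^{-\gamma M/4}$.

\begin{lem}\label{lem:window}
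Almost surely, for all large $n$:
\begin{enumerate}
\item $|DF_\mu^M(y_n)|\geq e^{c_2M}$;
\item $|F_\mu'(b_i)|\geq\delta$ for $0\leq i\leq(1-\eta)M$;
\item from the first time in the window at which $a_n(\lambda_t)$ has $F_\mu$-depth at least $\eta M/2$, it stays within $O(e^{-\gamma M})$ of $y_n$ until time $s_n$.
\end{enumerate}
\end{lem}
\begin{proof}
Condition on the path up to $\tau_n$. Then $a_n(\lambda_t)$, for $t\geq \tau_n$, is a time change of an initial part of a spherical Brownian motion $\beta$ started on $\partial\Delta$. The point $y_n$ is the exit point of $\beta$ from $D_M$. Since $F_\mu^i:D_M\to D_{M-i}$ is proper, $b_i$ is the exit point from $D_{M-i}$ of a Brownian motion started in $\overline\Delta$. We show that each assertion fails with probability exponentially small in $M$, and apply Borel--Cantelli.

Assertion (3) is Lemma \ref{lem:tail}(2). The same lemma shows that $y_n$ is within $O(e^{-c_1M})$ of the Julia set of $F_\mu$, outside an exponentially unlikely event.

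Each critical orbit of $F_\mu$ visits a fixed thin neighborhood of $\partial\Delta$ at most once. The law of $b_M\in\partial\Delta$ has bounded density. So, outside an event of probability $O(e^{-c_1M/2})$, the disk of radius $e^{-c_1M/2}$ about $b_M$ avoids the post-critical set. Its pullback to $y_n$ is then univalent and lies in the basin. Koebe's one-quarter theorem gives $|DF_\mu^M(y_n)|\gtrsim e^{c_1M/2}$, which proves (1).

For (2), let $j=M-i\geq\eta M$. Consider a disk of small radius $r$ that meets $\partial D_j$. By \eqref{eq:lip}, every point of the doubled disk has depth at least $\min(j,\log(1/r)/\log L)-O(1)$. Harmonic measure on $\partial D_j$ is the Riesz measure of the Green function of $D_j$, extended by zero. So the measure of the disk is at most a constant times the supremum of this function on the doubled disk. By Lemma \ref{lem:tail}(2), it is $O(\vartheta^{-j}+r^\alpha)$ for some $\alpha>0$.

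Finally, the points with $|F'_\mu|<\delta$ lie in boundedly many disks whose radius is a fixed positive power of $\delta$. Summing over $i$ proves (2).
\end{proof}

\subsection{Expanding blocks}
Let $S_i=\log|DF_\mu^i(y_n)|$ and $c_3=c_2/4$. By Lemma \ref{lem:window}(1) and the choice of $\eta$, we have $S_i\geq c_2M/2$ at $i=\lfloor(1-\eta)M\rfloor$. Let $\ell=\ell_n$ maximize $S_i-c_3i$ over $0\leq i\leq(1-\eta)M$. Then
\begin{equation}\label{eq:pliss}
\ell\geq\frac{c_3M}{\log L},\qquad |DF_\mu^{\ell-i}(b_i)|\geq e^{c_3(\ell-i)}\quad(0\leq i\leq\ell).
\end{equation}

Let $\lambda=\lambda_t$ with $t\geq\tau_n$. Suppose $z_0,\dots,z_\ell$ is an $F_\lambda$-orbit with $|z_i-b_i|\leq\delta^2$ for all $i$. By Lemma \ref{lem:window}(2),
$$
z_{i+1}-b_{i+1}=F_\mu'(b_i)(1+O(\delta))(z_i-b_i)+O(|\lambda-\mu|),
$$
and $F_\lambda'(z_i)=F'_\mu(b_i)(1+O(\delta))$. Since $M\delta\to0$, products of the factors $1+O(\delta)$ tend to $1$. By \eqref{eq:pliss}, every product of consecutive derivatives $|F'_\mu(b_i)|$ in the block is at least $L^{-M}$. Solving the recursion backwards and using \eqref{eq:frozen}, we get
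\begin{equation}\label{eq:back}
|z_i-b_i|\leq2e^{-c_3(\ell-i)}|z_\ell-b_\ell|+e^{-c_1n/2}.
\end{equation}

\begin{lem}\label{lem:shadow}
Almost surely, for all large $n$ and all $t\in[s_n,\zeta]$,
$$
|a_n(\lambda_t)-y_n|\leq e^{-\gamma M}\qquad\text{and}\qquad |a_{n+i}(\lambda_t)-b_i|\leq\delta^2\quad(0\leq i\leq\ell).
$$
\end{lem}
\begin{proof}
Take $n$ beyond the threshold of Lemma \ref{lem:window} and \eqref{eq:frozen}. Fix $T<\zeta$. We prove the statement for $t\in[s_n,T]$ by downward induction on $n$. It is vacuous once $\tau_n>T$.

Let $n'=n+\ell$. At time $s_n$, each $a_{n+i}$ is within $O(e^{-c_1n/2})$ of $b_i$. The point $b_\ell$ has $F_\mu$-depth greater than $\eta M$. So the window of $n'$ has already begun at time $s_n$. By \eqref{eq:lip}, $a_{n'}$ has depth at least $\eta M-O(1)\geq\eta M_{n'}/2$ at that time, for the map $F_{\lambda_{\tau_{n'}}}$.

Lemma \ref{lem:window}(3) for $n'$ now controls $a_{n'}$ from time $s_n$ until $s_{n'}$, and the induction hypothesis controls it afterwards. Thus $a_{n'}(\lambda_t)$ stays within $O(e^{-\gamma M})$ of $y_{n'}$ on $[s_n,T]$. Therefore
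$$
|a_{n'}(\lambda_t)-b_\ell|=O(e^{-\gamma M})\qquad(s_n\leq t\leq T).
$$
As long as all $|a_{n+i}(\lambda_t)-b_i|\leq\delta^2$, inequality \eqref{eq:back} improves these bounds to $O(e^{-\gamma M})=O(\delta^4)$. By continuity they hold on all of $[s_n,T]$.

For $i=0$, \eqref{eq:back} gains the factor $e^{-c_3\ell}$, which absorbs the constant. This gives $|a_n(\lambda_t)-y_n|\leq e^{-\gamma M}$ and closes the induction. The constants do not depend on $T$, so we may let $T\to\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
It suffices to treat a sequence $\varepsilon\to0$. Assertion (2) follows from Lemma \ref{lem:shadow} and \eqref{eq:sn}.

At $t=\zeta$, the lemma shows that the derivatives along $v_n,\dots,v_{n+\ell_n}$ agree with those along $b_0,\dots,b_\ell$ up to a total factor of $2$. So for large $n$,
$$
|DF_*^{\ell_n}(v_n)|\geq e^{c_3\ell_n/2},\qquad |DF_*^i(v_n)|\geq\tfrac12L^{-M_n}\quad(i\leq\ell_n).
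$$
Split the segment from $n$ to $n+j$ into the consecutive blocks $n\mapsto n+\ell_n$. Only the last block is incomplete, and it has length at most $\varepsilon(n+j)$. Hence
$$
|DF_*^j(v_n)|\geq\tfrac12e^{c_3j/2}(Le^{c_3})^{-\varepsilon(n+j)}.
$$
Since $\varepsilon$ is arbitrarily small, this gives (1) with $c=c_3/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ce}]
Proposition \ref{prop:exp}(1) with $n$ fixed gives the first assertion for $F_*$. With $j=1$ it gives the second. Both pass to $f_{\lambda_*}$, because its spherical derivative is bounded.
\end{proof}

\section{From expanding orbits to transversality}\label{sec:trans}
From now on we assume that no $v_n$ is critical. This holds almost surely in our application to $\Rat_d$. Then for every $\varepsilon>0$,
\begin{equation}\label{eq:CE}
|DF_*^j(v_n)|\gtrsim e^{cj-\varepsilon n}\qquad\text{for all }n,j\geq0 .
\end{equation}
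Put $A_n=|DF_*^n(v_0)|$. Let $\dot F$ denote the differential of $F$ in $\lambda$, and define the linear form
\begin{equation}\label{eq:xi}
\xi=da(\lambda_*)+\sum_{j\geq0}\frac{\dot F_*(v_j)}{DF_*^{j+1}(v_0)} .
\end{equation}

\subsection{Inverse branches}
\begin{lem}\label{lem:branch}
Let $\varepsilon>0$ be small and $n$ large. For $|\lambda-\lambda_*|$ and $|z-v_n|$ less than $e^{-4\varepsilon n}$, there is a holomorphic branch $\Psi_n(\lambda,z)$ of $F_\lambda^{-n}(z)$ with $\Psi_n(\lambda_*,v_n)=v_0$. For $j\leq n$, the derivative of $F_\lambda^j$ at $\Psi_n(\lambda,z)$ has modulus between $A_j/2$ and $2A_j$.

On the domain of half this size, $h_z(\lambda)=a(\lambda)-\Psi_n(\lambda,z)$ satisfies
\begin{equation}\label{eq:dh}
dh_z=\xi+O\big(e^{-cn/2}+e^{8\varepsilon n}|\lambda-\lambda_*|\big).
\end{equation}
\end{lem}
\begin{proof}
Pull $z$ back one step at a time along $v_n,v_{n-1},\dots$. Suppose the total distortion so far is less than $2$. Solving the linearized recursion as in \eqref{eq:back}, and using \eqref{eq:CE}, the current point is within $O(e^{-3\varepsilon n})$ of the reference orbit. Since $|F_*'(v_j)|\gtrsim e^{-\varepsilon n}$, the next inverse branch is defined there, and the relative change in $F'$ at that step is $O(e^{-\varepsilon n})$. The total distortion over $n$ steps therefore tends to $1$.

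Differentiating $F_\lambda^n(\Psi_n(\lambda,v_n))=v_n$ shows that $dh_{v_n}(\lambda_*)$ is the $n$-th partial sum in \eqref{eq:xi}. It equals $\xi+O(e^{-cn})$. Since $\Psi_n$ is bounded, Cauchy's estimate bounds its second derivatives in $\lambda$ by $O(e^{8\varepsilon n})$. Also $\Psi_n(\lambda,z)-\Psi_n(\lambda,v_n)=O(1/A_n)$, so its differential in $\lambda$ is $O(e^{4\varepsilon n}/A_n)$. This proves \eqref{eq:dh}.
\end{proof}

We shall use the lemma along the path as follows. Fix a small $\varepsilon_1$, and then $\varepsilon$ much smaller than both $\varepsilon_1$ and $\gamma_{\varepsilon_1}$. For $t$ close to $\zeta$, put
\begin{equation}\label{eq:Nn}
k=\max\{j:\tau_j\leq t\},\qquad n=\lfloor(1-2\varepsilon_1)k\rfloor .
\end{equation}
Then $a_{k+1}(\lambda_s)\in\Delta$ for $s\leq t$.

For $s\in[t,\zeta]$, Proposition \ref{prop:exp}(2) puts $a_n(\lambda_s)$ well inside the domain of $\Psi_n$. It also puts $a_j(\lambda_s)$, for all large $j\leq n$, in a disk about $v_j$ on which $F_{\lambda_s}$ is injective. For the finitely many other $j$, this holds by continuity. Hence
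\begin{equation}\label{eq:onbranch}
a(\lambda_s)=\Psi_n(\lambda_s,a_n(\lambda_s))\qquad(t\leq s\leq\zeta).
\end{equation}

\subsection{Transversality}\label{subsec:trans}
We now work in a coordinate ball $W\subseteq\Rat_d$. The path runs in a component $\mathcal H_0$ of $\mathcal H\cap W$, and $\zeta$ is its exit time.

Brownian motion avoids proper analytic sets. We may therefore assume that at $\lambda_*$ the critical points are simple, no critical orbit meets a critical point again or lands on a periodic orbit, and the cycles of $\mathcal H_0$ have multipliers different from $0$ and $1$. We choose $W$ so that the critical points and these cycles are holomorphic on $W$. We also require that the cycles which are attracting at $\lambda_*$, and the critical points they attract there, keep these properties on $W$. Countably many balls suffice.

To each degeneration at $\lambda_*$ we attach a linear form $\xi$.
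\begin{itemize}
\item For a cycle with multiplier $\rho$, put $\xi=d\rho(\lambda_*)$.
\item For a critical point, let $a$ be one of its forward images that tends to $p$ under $F$. Define $\xi$ by \eqref{eq:xi}. Here $\mathcal H_0\subseteq\Omega$, and the two exit times agree.
\end{itemize}

\begin{prop}\label{prop:trans}
Almost surely, the forms $\xi_1,\xi_2$ of two distinct degenerations at $\lambda_*$ are linearly independent.
\end{prop}
\begin{proof}
For each attracting cycle of $\mathcal H_0$, let $\varphi$ be the Koenigs function at $p$, so that $\varphi\circ F=\rho\varphi$. For each critical point attracted to the cycle, choose a forward image in the $F$-basin of $p$. We take from \cite{MS98} the following consequence of quasiconformal deformation of the quotient tori. On $\mathcal H_0$, the multipliers, together with the ratios of the values of $\varphi$ at these points to one of them in each cycle, have generically independent differentials.

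Consider a cycle that is still attracting at $\lambda_*$. It still attracts a critical point, whose chosen image $x_0$ we use as the denominator of the ratios. Let $\sigma$ be the holomorphic map on $W$ consisting of the multipliers of all such cycles and the ratios for the critical points they still attract. Almost surely $\sigma$ is a submersion at $\lambda_*$. We write $d\sigma$ for the wedge product of the differentials of its coordinates.

For a degenerating cycle put $\alpha=d\rho$. For a degenerating critical point put
$$
\alpha=\frac{\varphi(x_0)}{\varphi'(a)}\;d\Big(\frac{\varphi(a)}{\varphi(x_0)}\Big).
$$
Then $\Theta=d\sigma\wedge\alpha_1\wedge\alpha_2$ is a meromorphic form on $\mathcal H_0$ that does not vanish identically. We claim that
\begin{equation}\label{eq:theta}
\Theta(\lambda_t)\longrightarrow d\sigma(\lambda_*)\wedge\xi_1\wedge\xi_2\qquad\text{as }t\to\zeta .
\end{equation}
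The claim proves the proposition. Indeed, a nonzero coefficient of $\Theta$, evaluated along the path, is a time-changed spherical Brownian motion. If it converges, its limit is the position of that motion at a finite time. This is almost surely not $0$.

To prove \eqref{eq:theta}, it suffices to show, for a degenerating critical point, that $\alpha(w)-\xi(w)\to0$ uniformly over unit vectors $w$ at $\lambda_t$ tangent to the fiber of $\sigma$. Let a dot denote the derivative along $w$ with $z$ fixed. Let $\theta$ be the derivative of $\log\varphi(x_0)$ along $w$, and put
$$
X=-\frac{\dot\varphi-\theta\varphi}{\varphi'} .
$$
Since $\dot\rho=0$, differentiating $\varphi\circ F=\rho\varphi$ gives $\dot F=X\circ F-F'X$. Also $\alpha(w)=da(w)-X(a)$. So for every $i$,
\begin{equation}\label{eq:alpha}
\alpha(w)=da(w)+\sum_{j<i}\frac{\dot F(a_j)}{DF^{j+1}(a)}-\frac{X(a_i)}{DF^i(a)} .
\end{equation}

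Let $U$ be the immediate basin of $\infty$ for $F_*$, and let $g$ be its Green function. Choose $b$ so small that \eqref{eq:green} holds for $F_*$ where $g\leq b$, and that the compact shell $Q=\{b\leq g\leq Cb\}$ avoids $\overline\Delta$ and the post-critical set of $F_*$.

For $\lambda$ near $\lambda_*$, the zeros of $\varphi'$ near $Q$ are simple. They are iterated preimages of critical points that are still attracted at $\lambda_*$. The numerator of $X$ vanishes at the critical points of $F$ in question, because their ratios are constant along $w$. It vanishes at their preimages by the differentiated functional equation. So $X$ is holomorphic and uniformly bounded near $Q$.

Take $k,n$ as in \eqref{eq:Nn}, and let $z=a_n(\lambda_t)$. For $s\in[\tau_n,t]$ we have $a_{k+1}(\lambda_s)\in\Delta$. By \eqref{eq:lip} and Lemma \ref{lem:tail}(1), the curve $a_n(\lambda_s)$ lies in the basin of $F_*$. It starts on $\partial\Delta$, so $z\in U$. Moreover $z$ is close to $v_n\notin U$.

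The $F_*$-orbit of $z$ therefore enters $Q$ after some number $l\leq3\varepsilon_1k$ of steps. Disks of a fixed radius centered in $Q$ pull back univalently, with images omitting $\Delta$. Hence $|DF_*^l(z)|\gtrsim1$. It follows that each factor and each initial partial product of this derivative is $\gtrsim L^{-l}$. Since $|\lambda_t-\lambda_*|\leq e^{-c_1k}$ and $\varepsilon_1$ is small, the same bounds hold for $F_{\lambda_t}$, and $a_{n+l}(\lambda_t)$ is close to $Q$.

Now use \eqref{eq:alpha} with $i=n+l$. By \eqref{eq:onbranch} and Lemma \ref{lem:branch}, the terms with $j<n$ are $O(e^{-cj})$, and each converges to the corresponding term of \eqref{eq:xi}. The remaining terms sum to $O(k\,e^{-cn}L^{3\varepsilon_1k})$, which tends to $0$. This proves \eqref{eq:theta}.
\end{proof}

\section{From transversality to a single degeneration}\label{sec:single}
We show that, at small scales, a degeneration depends only on the planar Brownian motion $\xi(\lambda_t)$. Two independent forms give two planar motions that are not perfectly correlated, and these cannot determine the same exit time.

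\subsection{The boundary is almost a cylinder}
For small $R>0$ we define a relatively closed set $Y_R\subseteq W$. For a cycle, let $Y_R=\{|\rho|\geq1\}$. For a critical point, let
$$
Y_R=\{\lambda: N(\lambda)>n(R)\},\qquad n(R)=\lceil(4/c)\log(1/R)\rceil .
$$
In both cases $Y_R$ contains every parameter at which the degeneration occurs.

\begin{lem}\label{lem:flat}
Let $\kappa>0$ be sufficiently small, depending only on $W$. Almost surely, for each degeneration at $\lambda_*$ with $\xi\neq0$, there is $R_0>0$ such that the following hold for all $R<R_0$.
\begin{enumerate}
\item[(a)] Suppose a complex line meets $B(\lambda_*,R^{1-\kappa})$ and has a unit direction vector $w$ with $|\xi(w)|\geq|\xi|/2$. Then it contains a point $\lambda'\in Y_R$ with
$$
|\lambda'-\lambda_*|\leq R^{1-2\kappa},\qquad|\xi(\lambda'-\lambda_*)|\leq R^{1+6\kappa}.
$$
\item[(b)] If $R^{2+2\kappa}\leq\zeta-t\leq R_0$, then $Y_R$ contains no point $\lambda'$ with
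$$
|\lambda'-\lambda_t|\leq R^{1-\kappa},\qquad|\xi(\lambda'-\lambda_t)|\leq R^{1+4\kappa}.
$$
\end{enumerate}
\end{lem}
\begin{proof}
We first treat a critical point. The numbers $\varepsilon_1$, $\varepsilon$ and the exponent $\eta$ in \eqref{eq:rough} are chosen much smaller than $\kappa$.

For (a), apply Lemma \ref{lem:branch} with $n=n(R)$. On $B(\lambda_*,R^{1-2\kappa})$ we have $dh_{v_n}=\xi+O(R^{1/2})$, and $h_{v_n}(\lambda_*)=0$. By Rouch\'e's theorem, $h_{v_n}$ has a zero $\lambda'$ on the line within this ball. It satisfies $|\xi(\lambda'-\lambda_*)|=O(R^{3/2-2\kappa})$. Since $a_n(\lambda')=v_n\notin\Delta$, it lies in $Y_R$.

For (b), take $k,n$ as in \eqref{eq:Nn}. By \eqref{eq:onbranch}, $h_{v_n}(\lambda_s)=O(1/A_n)$ for $s\in[t,\zeta]$. By \eqref{eq:dh} and Lemma \ref{lem:tail}(1), there is $c_4>0$, depending only on $W$, with
$$
|\xi(\lambda_s-\lambda_*)|\lesssim\frac1{A_n}+e^{-c_4n}|\lambda_s-\lambda_*|\qquad(t\leq s\leq\zeta).
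$$
By \eqref{eq:rough},
$$
(\zeta-t)^{1/2+\eta}\lesssim\frac1{A_n}+e^{-c_4n}(\zeta-t)^{1/2-\eta}.
$$
The point $\lambda_t$ is within $(\zeta-t)^{1/2-\eta}$ of a parameter of infinite depth. So \eqref{eq:lip} gives $n\gtrsim\log(1/(\zeta-t))$, and the last term is negligible for small $\eta$. Therefore
$$
e^{cn}\lesssim A_n\lesssim(\zeta-t)^{-1/2-\eta},\qquad\text{and hence}\qquad A_n\leq R^{-1-2\kappa}.
$$
In particular $n\leq(2/c)\log(1/R)$.

Let $\lambda'$ be as in (b), and let $z=a_n(\lambda_t)$, so that $h_z(\lambda_t)=0$. After decreasing $c_4$, \eqref{eq:dh} gives $dh_z=\xi+O(e^{-c_4n})$ on the segment from $\lambda_t$ to $\lambda'$. Put $c_5=c_4/\log L$. As $A_n\leq L^n$, we obtain
$$
A_n|h_z(\lambda')|\lesssim A_nR^{1+4\kappa}+A_n^{1-c_5}R^{1-\kappa}\lesssim R^{2\kappa},
$$
provided $5\kappa\leq c_5$. By Koebe's theorem, $a(\lambda')$ lies in the image of $\Psi_n(\lambda',\cdot)$, and $|a_n(\lambda')-z|\lesssim R^{2\kappa}$.

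The point $z$ has $F_{\lambda_t}$-depth at most $k+1-n\leq3\varepsilon_1k$, and $L^{3\varepsilon_1k}\leq R^{-\kappa}$. By \eqref{eq:lip}, $N(\lambda')\leq k+2\leq n(R)$. So $\lambda'\notin Y_R$.

Now consider a cycle. For (a), solve $\rho(\lambda')=\rho(\lambda_*)$ on the line.

For (b), localize to a ball on which $|d\log\rho|\asymp1$. There $-\log|\rho(\lambda_t)|$ is a real Brownian motion with a time change of rate comparable to $1$. After it first reaches $2^{-j}$, the remaining lifetime exceeds $2^{-2j(1-\eta)}$ with probability $O(2^{-j\eta})$. By Borel--Cantelli,
$$
1-|\rho(\lambda_t)|\geq(\zeta-t)^{1/2+\eta}
$$
for $t$ close to $\zeta$. On the other hand, Taylor's formula and \eqref{eq:rough} give
$$
|\rho(\lambda')-\rho(\lambda_t)|\lesssim R^{1+4\kappa}+R^{1-\kappa}\big(R^{1-\kappa}+(\zeta-t)^{1/2-\eta}\big).
$$
This is smaller than $(\zeta-t)^{1/2+\eta}$ when $\zeta-t\geq R^{2+2\kappa}$. So $|\rho(\lambda')|<1$.
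\end{proof}

\subsection{Two facts about exit times}
\begin{lem}\label{lem:atom}
There is a function $\omega(\delta)\to0$ as $\delta\to0$, depending only on $m$, such that the Brownian exit time $\zeta$ from any open subset of $\C^m$ satisfies
$$
\Prob\big(u<\zeta\leq(1+\delta)u\big)\leq\omega(\delta)\qquad(u>0).
$$
\end{lem}
\begin{proof}
By scaling, take $u=1$. Let $P_t$ be the killed heat semigroup, with kernel $p_t$. Let $B$ be the ball of radius $r$ about the starting point $\mu$. The probability is at most
$$
\big\langle p_{1/2}(\mu,\cdot),\,(P_{1/2}-P_{1/2+\delta})1_B\big\rangle+\Prob(|\lambda_1-\mu|>r).
$$
The spectral theorem gives $\|P_{1/2}-P_{1/2+\delta}\|\leq2\delta$. The $L^2$ norm of $p_{1/2}(\mu,\cdot)$ is at most that of the free heat kernel. So the first term is $O(\delta r^m)$. Take $r=\delta^{-1/(2m)}$.
\end{proof}

We also use Gebelein's inequality \cite[Chapter 10]{Jan97}. Let $\xi_1,\xi_2$ be nonzero linear forms, and let $\lambda_t$ be Brownian motion in $\C^m$. Any square-integrable functionals of the paths $\xi_1(\lambda_t)$ and $\xi_2(\lambda_t)$, respectively, have correlation at most
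\begin{equation}\label{eq:geb}
\frac{|\langle\xi_1,\xi_2\rangle|}{|\xi_1|\,|\xi_2|}.
\end{equation}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that two given degenerations occur together with positive probability.

For a constant $C$, consider the parameters at which the orbit of $a$ avoids $\Delta$ and $|DF^j(a)|\geq e^{cj}/C$ for all $j$. The $j$-th term of \eqref{eq:xi} is $O(e^{-cj})$ on this set, and its Lipschitz constant grows at most exponentially in $j$. So $\xi$ is H\"older there, with an exponent $\alpha\in(0,1]$ depending only on $W$. The form $d\rho$ is Lipschitz. Fix $\kappa<\alpha/30$ as in Lemma \ref{lem:flat}.

By Proposition \ref{prop:trans} and a countable exhaustion, there are a compact set $E$ and a number $R_0$ with the following properties. On $E$, the forms $\xi_1,\xi_2$ are $\alpha$-H\"older and uniformly independent. With positive probability, both degenerations occur, $\lambda_*\in E$, and Lemma \ref{lem:flat} holds for both with this $R_0$. Call such a path \emph{good}. Extend $\xi_1,\xi_2$ to H\"older functions on $W$.

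\medskip\noindent{\bf Step 1: restarting near the boundary.}
Apply L\'evy's zero--one law along stopping times that increase strictly to $\zeta$. By the strong Markov property, there is a sequence of starting points $\mu\in\mathcal H_0$ along which the path is good with probability tending to $1$, and $\zeta\to0$ in probability. All limits below are along this sequence.

By Lemma \ref{lem:atom}, $\zeta$ has no atoms. Choose $R$ with $\Prob(\zeta\leq R^2)=1/2$. Then $R\to0$. With probability tending to $1$, we have $\zeta\leq R_0$ and
\begin{equation}\label{eq:stay}
|\lambda_t-\mu|\leq R^{1-\kappa/2}\qquad(t\leq R^2).
\end{equation}

\medskip\noindent{\bf Step 2: the forms are known at the start.}
Some good path has $\zeta\leq R^2$ and satisfies \eqref{eq:stay}. So there is a parameter within $R^{1-\kappa/2}$ of $\mu$ at which both degenerations occur. It belongs to $Y_{R'}$ for $R'=R^{1-6\kappa}$.

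Apply Lemma \ref{lem:flat}(b) at $t=0$ and scale $R'$. Since $(R')^{1+4\kappa}$ is much larger than $R^{1-\kappa/2}$, every good path with $\zeta\leq R_0$ has $\zeta<(R')^{2+2\kappa}\leq R$. Hence $|\lambda_*-\mu|\leq R^{1/3}$ with probability tending to $1$. The nonrandom forms $\hat\xi_j=\xi_j(\mu)$ then satisfy
\begin{equation}\label{eq:hat}
|\hat\xi_j-\xi_j(\lambda_*)|=O(R^{\alpha/3}),\qquad j=1,2 .
\end{equation}
In particular, they are uniformly independent.

\medskip\noindent{\bf Step 3: each form determines the exit time.}
Let $w_j$ be orthogonal to $\ker\hat\xi_j$, with $\hat\xi_j(w_j)=1$. Put $\beta_j(t)=\hat\xi_j(\lambda_t-\mu)$, where the Brownian motion is no longer stopped. Let $Y_R^j$ be the set $Y_R$ for the $j$-th degeneration. Let $\mathcal A_j$ be the event that, at some time $t\leq R^2$,
$$
|s-\beta_j(t)|\leq R^{1+5\kappa}\quad\text{for some }s\in\C\text{ with }\mu+sw_j\in Y_R^j .
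$$
This event depends only on the path $\beta_j$.

Consider a good path with $\zeta\leq R_0$ that satisfies \eqref{eq:stay} and \eqref{eq:hat}. If $\zeta\leq R^2$, Lemma \ref{lem:flat}(a) gives a point $\lambda'=\mu+sw_j\in Y_R^j$ with
$$
|s-\beta_j(\zeta)|=|\hat\xi_j(\lambda'-\lambda_*)|\leq R^{1+6\kappa}+O(R^{\alpha/3+1-2\kappa})\leq R^{1+5\kappa}.
$$
So $\mathcal A_j$ occurs.

Conversely, suppose $\mathcal A_j$ occurs, with time $t$ and point $\lambda'=\mu+sw_j$. By \eqref{eq:stay} and \eqref{eq:hat},
$$
|\lambda'-\lambda_t|\leq R^{1-\kappa},\qquad|\xi_j(\lambda_*)(\lambda'-\lambda_t)|\leq R^{1+4\kappa}.
$$
Lemma \ref{lem:flat}(b) then forces $\zeta<R^2+R^{2+2\kappa}$.

By Lemma \ref{lem:atom}, each $\mathcal A_j$ differs from $\{\zeta\leq R^2\}$ by an event of probability tending to $0$. So $\Prob(\mathcal A_j)\to1/2$, and the correlation of $1_{\mathcal A_1}$ and $1_{\mathcal A_2}$ tends to $1$. This contradicts \eqref{eq:geb}, since $\hat\xi_1$ and $\hat\xi_2$ are uniformly independent.

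\medskip\noindent{\bf Step 4: the two cases.}
We have shown that almost surely exactly one degeneration occurs.

Suppose it concerns a critical point. Then all the other critical points are attracted to attracting cycles. Its orbit almost surely contains no further critical point, so Theorem \ref{thm:ce} gives the Collet--Eckmann condition. In particular it lies in the Julia set. This is case (1).

Suppose it concerns a cycle. Then $\rho(\lambda_t)$ is a time-changed planar Brownian motion, stopped on first reaching the unit circle. So the law of $\arg\rho(\lambda_*)$ is absolutely continuous. The rotation number is almost surely Diophantine, and the cycle is linearizable by Siegel's theorem. This is case (2).
\end{proof}

\begin{thebibliography}{QRWY15}

\bibitem[BC85]{BC85} M. Benedicks and L. Carleson, \emph{On iterations of $1-ax^2$ on $(-1,1)$}, Ann. of Math. 122 (1985).

\bibitem[Ber70]{Ber70} L. Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups: I}, Ann. of Math. 91 (1970).

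\bibitem[CWY22]{CWY22} J. Cao, X. Wang and Y. Yin, \emph{Boundaries of capture hyperbolic components}, arXiv:2206.07462.

\bibitem[CWY25]{CWY25} J. Cao, X. Wang and Y. Yin, \emph{Boundary of the central hyperbolic component II: boundary extension theorem}, arXiv:2509.07350.

\bibitem[DeM03]{DeM03} L. DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

\bibitem[DGV21]{DGV21} H. De Th\'elin, T. Gauthier and G. Vigny, \emph{Parametric Lyapunov exponents}, Bull. Lond. Math. Soc. 53 (2021).

\bibitem[GWW25]{GWW25} Y. Gao, X. Wang and Y. Wang, \emph{Boundaries of the bounded hyperbolic components of polynomials}, arXiv:2504.16496.

\bibitem[GSm98]{GSm98} J. Graczyk and S. Smirnov, \emph{Collet, Eckmann and H\"older}, Invent. Math. 133 (1998).

\bibitem[GS00]{GS00} J. Graczyk and G. \'Swi\c{a}tek, \emph{Harmonic measure and expansion on the boundary of the connectedness locus}, Invent. Math. 142 (2000).

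\bibitem[Jan97]{Jan97} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem[JX23]{JX23} Z. Ji and J. Xie, \emph{DAO for curves}, arXiv:2302.02583.

\bibitem[Lev14]{Lev14} G. Levin, \emph{Perturbations of weakly expanding critical orbits}, in Frontiers in Complex Dynamics, Princeton University Press, 2014.

\bibitem[Luo20]{Luo20} Y. Luo, \emph{On hyperbolic rational maps with finitely connected Fatou sets}, arXiv:2004.02797.

\bibitem[McM88]{McM88} C. McMullen, \emph{Automorphisms of rational maps}, in Holomorphic Functions and Moduli I, Springer, 1988.

\bibitem[MS98]{MS98} C. McMullen and D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics III: the Teichm\"uller space of a holomorphic dynamical system}, Adv. Math. 135 (1998).

\bibitem[Mil12]{Mil12} J. Milnor, \emph{Hyperbolic components}, in Conformal Dynamics and Hyperbolic Geometry, Contemp. Math. 573, 2012.

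\bibitem[PR98]{PR98} F. Przytycki and S. Rohde, \emph{Porosity of Collet--Eckmann Julia sets}, Fund. Math. 155 (1998).

\bibitem[QRWY15]{QRWY15} W. Qiu, P. Roesch, X. Wang and Y. Yin, \emph{Hyperbolic components of McMullen maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[RY99]{RY99} D. Revuz and M. Yor, \emph{Continuous martingales and Brownian motion}, third edition, Springer, 1999.

\bibitem[Smi00]{Smi00} S. Smirnov, \emph{Symbolic dynamics and Collet--Eckmann conditions}, Int. Math. Res. Not. (2000).

\bibitem[Tsu00]{Tsu00} M. Tsujii, \emph{A simple proof for monotonicity of entropy in the quadratic family}, Ergodic Theory Dynam. Systems 20 (2000).

\end{thebibliography}

\end{document}
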